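\documentclass[12pt]{article}
\usepackage{amssymb, amsmath, amsthm, fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Angle}[1]{\langle #1 \rangle}
\DeclareMathOperator{\cost}{cost}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{A simple bi-criteria approximation for $k$-means\\ by moving the points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Makarychev, Makarychev, Sviridenko, and Ward showed that for every $\beta>1$ one can find, in polynomial time, $\beta k$ centers whose $k$-means cost is within a factor $\alpha(\beta)$ of the optimum for $k$ centers, where $\alpha(\beta)$ never exceeds $9+\eps$ and tends to $1$ exponentially fast. We give a short, self-contained proof of this theorem, in which one deterministic algorithm meets all three of their bounds. The algorithm alternates between running local search and pushing the data points away from their centers, and then adds the extra centers greedily. It needs neither linear programming nor dimension reduction. Its guarantee is $1+2e^{1-\beta}+\delta$ for every $\beta\ge1$ and $\delta>0$. In particular, it gives a $(3+\delta)$-approximation for Euclidean $k$-means with no extra centers.
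\end{abstract}

\section{Introduction}

We study how well $k$-means can be approximated when the number of clusters may be exceeded by a constant factor.
\begin{definition}
An instance of \emph{$k$-means} consists of points $x_1,\dots,x_n\in\bbR^p$ and an integer $k\ge1$. A set of centers $C\subset\bbR^p$ has cost $\sum_j\min_{c\in C}\|x_j-c\|^2$, and $\OPT$ is the least cost of at most $k$ centers. A \emph{$(\beta,\alpha)$ bi-criteria approximation algorithm} returns at most $\beta k$ centers of cost at most $\alpha\cdot\OPT$.
\end{definition}

When the dimension is part of the input, the problem is APX-hard \cite{ACKS}. Kanungo et al.~\cite{Kanungo} proved that local search gives a $(9+\eps)$-approximation with $k$ centers, and that the factor $9$ is tight for that algorithm. Makarychev, Makarychev, Sviridenko, and Ward \cite{MMSW} showed that extra centers help a great deal. For every $\beta>1$, they gave three algorithms with the following factors, up to a loss of $1+\eps$:\footnote{The 2015 arXiv version prints the denominator $\beta-1$ in $\alpha_1$ as $1-\beta$. This is a misprint, since it would make $\alpha_1(2)$ negative. That version states $\alpha_3$ without proof.}
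\begin{gather*}
\alpha_1(\beta)=1+e^{-\beta}\Big(\frac{6\beta}{\beta-1}+\frac{(\beta-1)^2}{\beta}\Big),\qquad
\alpha_2(\beta)=\Big(1+\frac2\beta\Big)^2,\\
\alpha_3(\beta)=\max\Big(1+8e^{-\beta},\ \frac{\beta(e^{-1}+8e^{-\beta})}{\beta-1}\Big).
\end{gather*}
They first discretize the problem, using the Johnson--Lindenstrauss lemma and Matou\v{s}ek's approximate centroid sets. Their main bound $\alpha_1$ comes from randomized rounding of a linear program; its analysis uses a Poisson coupling, several conditional expectations, and a maximization over three parameters. The bound $\alpha_2$ comes from local search, and $\alpha_3$ from pipage rounding.

There are two other approaches to such results. One is to run $k$-means++ for extra steps \cite{ADK,Wei}, but even the recent bound of Kaplan and Naori \cite{KN} stays above $2.6$ for all $\beta$. The other is to add centers greedily, as studied by Hsu and Telgarsky \cite{HT}. This turns a $\rho$-approximation with $k$ centers into a $(\beta,\,1+(\rho-1)e^{1-\beta})$ approximation, so it recovers all three bounds once $\rho\le1+8/e\approx3.94$. The difficulty then lies in obtaining such a $\rho$. A series of papers \cite{ANSW,CEMN,CCGGLW,BGHLWW} lowered the factor from $9$ to $4$. Anand et al.~\cite{Spectral} then reached $3+\ln2+\eps$, using a spectral analysis of dual fitting and a separate algorithm for stable instances. Byrka et al.~\cite{Byrka} reached $11/3+\eps$, using iterative LP rounding and a reduction that removes surplus centers. Both proofs are much more involved than that of \cite{MMSW}.

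\subsection{Our Results}
We show that a good enough $\rho$ can be obtained from ordinary local search by a few lines of linear algebra. This yields the following theorem.

\begin{theorem}\label{thm:main}
For every $\beta\ge1$ and $\delta\in(0,1]$, there is a deterministic $(\beta,\,1+2e^{1-\beta}+\delta)$ bi-criteria approximation algorithm for $k$-means. On rational inputs of bit length $L$, it runs in time $n^{O(1/\delta^2)}\poly(L)$.
\end{theorem}

\begin{corollary}[the bounds of \cite{MMSW}]
For every fixed $\beta>1$, there is a polynomial-time $(\beta,\alpha)$ bi-criteria approximation algorithm for $k$-means with $\alpha=\min(\alpha_1(\beta),\alpha_2(\beta),\alpha_3(\beta))$.
\end{corollary}
\begin{proof}
With $\delta=e^{-\beta}/2$, the factor in Theorem~\ref{thm:main} is less than $1+6e^{-\beta}$. Clearly $\alpha_1$ and $\alpha_3$ exceed this value. So does $\alpha_2$, since $\alpha_2(\beta)>1+4/\beta\ge1+4e^{1-\beta}$.
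\end{proof}

The same argument covers the sharper form of $\alpha_1$ given in \cite{MMSW}: it is a maximum over $\gamma\in[0,1]$, and letting $\gamma\to0$ shows that it is at least $1+8e^{-\beta}$. Here are some values, rounded up.
\begin{center}
\begin{tabular}{l|cccc}
$\beta$ & $1.3$ & $1.5$ & $2$ & $3$\\ \hline
\cite{MMSW} & $6.45$ & $4.8$ & $2.59$ & $1.4$\\
Theorem~\ref{thm:main} & $2.49$ & $2.22$ & $1.74$ & $1.28$
\end{tabular}
\end{center}
For $\beta=1$ we get the factor $3+\delta$; the best earlier factor that we know of is $11/3+\eps$ \cite{Byrka}.

The idea is as follows. In the analysis of local search, the factor $9$ arises as $3+6$, where the $6$ comes from bounding an inner product by Cauchy--Schwarz. That inner product is also the rate at which the cost of the \emph{optimal} partition falls when every point moves away from its center in the \emph{local} optimum. So whenever local search does worse than a factor of $3$, it tells us how to move the points so that the optimal clusters become tighter, although we do not know these clusters. A quadratic potential shows that this cannot go on for long.

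This step, which occupies Section~\ref{sec:move}, is the only part of the proof that we believe to be new. Its telescoping argument is of the kind used for online gradient descent \cite{Zinkevich}. Perturbing the data has been used as a heuristic for escaping local optima \cite{ENFS}, and adding residuals back to the input is familiar from image restoration \cite{OBGXY}. The other ingredients are known, and we prove them in full. After fixing notation in Section~\ref{sec:prelim}, we discretize the centers in Section~\ref{sec:candidates}, following \cite{IKI,HT}. Section~\ref{sec:local} gives the local search analysis of \cite{Arya,Kanungo}, stopped just before Cauchy--Schwarz. Section~\ref{sec:greedy} gives the standard greedy argument \cite{NWF,HT}. The routine check of the running time is in Appendix~\ref{app:time}.

\section{Preliminaries}\label{sec:prelim}

Fix an integer $q\ge6$ and let $\eps=1/q$. We assume that $\beta k<n$, since otherwise we can open a center at every point.

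Because the points will move, we work with \emph{configurations} $U=(u_1,\dots,u_n)\in(\bbR^p)^n$. We regard them as vectors, with $\Angle{U,V}=\sum_j\Angle{u_j,v_j}$ and $\|U\|^2=\Angle{U,U}$. The input is the configuration $X=(x_1,\dots,x_n)$. For a list of centers $C$, let $\cost_U(C)=\sum_j\min_{c\in C}\|u_j-c\|^2$. A list may contain several centers at the same location, and we treat these as different centers.

If $o$ is the centroid of the points $u_j$ with $j\in S$, then expanding the squares gives
\begin{equation}\label{eq:centroid}
\sum_{j\in S}\|u_j-c\|^2=\sum_{j\in S}\|u_j-o\|^2+|S|\,\|o-c\|^2\qquad\text{for all }c\in\bbR^p.
\end{equation}

For the analysis, fix a partition $S_1,\dots,S_k$ of $\{1,\dots,n\}$ into nonempty clusters that is optimal for $X$. We keep this partition when the points move. Given $U$, let $o_i$ be the centroid of the points $u_j$ with $j\in S_i$, and define the configuration $QU$ by
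\[
(QU)_j=u_j-o_i\qquad\text{for }j\in S_i.
\]
The linear map $Q$ is the orthogonal projection onto the configurations that sum to zero on every $S_i$. The cost of our fixed partition on $U$ is $\|QU\|^2$. In particular, $\|QX\|^2=\OPT$.

\section{Reduction to a Finite Set of Centers}\label{sec:candidates}

Let $\calC(U)$ be the set of all averages of $q$ points of $U$, with repetitions allowed. We call its elements \emph{candidates}; there are at most $n^q$ of them.

\begin{lemma}[\cite{IKI}]\label{lem:candidates}
For every $U$ and $i$, there is a candidate $\tilde o_i\in\calC(U)$ such that
\[
\sum_{j\in S_i}\|u_j-\tilde o_i\|^2\le(1+\eps)\sum_{j\in S_i}\|u_j-o_i\|^2.
\]
\end{lemma}
\begin{proof}
Draw $q$ indices from $S_i$ uniformly and independently, and let $c$ be the average of the corresponding points. Then $\E\|o_i-c\|^2=\frac{1}{q|S_i|}\sum_{j\in S_i}\|u_j-o_i\|^2$. By \eqref{eq:centroid}, $c$ satisfies the required bound in expectation.
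\end{proof}

Given a list of centers $C$, define the \emph{gain} of cluster $i$ as the amount saved by reassigning all its points to $\tilde o_i$:
\[
g_i=\sum_{j\in S_i}\Big(\min_{c\in C}\|u_j-c\|^2-\|u_j-\tilde o_i\|^2\Big).
\]
By Lemma~\ref{lem:candidates},
\begin{equation}\label{eq:gain}
\sum_{i=1}^k g_i\ge\cost_U(C)-(1+\eps)\|QU\|^2.
\end{equation}

\section{Local Search}\label{sec:local}

\textbf{Algorithm.} Given a configuration $U$, start with any list $C$ of $k$ candidates from $\calC(U)$. A \emph{swap} replaces at most $q$ centers of $C$ with equally many candidates. As long as some swap brings the cost strictly below $(1-\eps/k)\cost_U(C)$, perform it. Return $C$ and the configuration $A=(a_1,\dots,a_n)$, where $a_j$ is a center of $C$ nearest to $u_j$. Thus $\cost_U(C)=\|U-A\|^2$.

\begin{lemma}\label{lem:local}
The output of local search satisfies
\[
(1-2\eps)\|U-A\|^2\le3\|QU\|^2-2\Angle{QU,\,U-A}.
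\]
\end{lemma}
\begin{proof}
Write $D=U-A$. For each $i$, choose a center $\pi(i)\in C$ nearest to $o_i$, and let $b_j=\pi(i)$ for $j\in S_i$. For $c\in C$, let
\[
r_c=\sum_{j:\,a_j=c}\big(\|u_j-b_j\|^2-\|u_j-a_j\|^2\big).
\]
Every term of this sum is nonnegative.

Suppose that $I\subseteq\{1,\dots,k\}$ and $B\subseteq C$ satisfy $|I|=|B|\le q$ and $\pi^{-1}(B)\subseteq I$. Consider the swap that closes $B$ and opens $\tilde o_i$ for $i\in I$. Reassign each cluster $S_i$ with $i\in I$ to $\tilde o_i$. Reassign every other point $u_j$ with $a_j\in B$ to $b_j$, which is still open. Since the algorithm has stopped,
\begin{equation}\label{eq:swap}
\sum_{i\in I}g_i\le\sum_{c\in B}r_c+\frac\eps k\|D\|^2.
\end{equation}

Call a center \emph{free} if it is not in the image of $\pi$. Partition $C$ into groups, each consisting of one non-free center $c$ and $|\pi^{-1}(c)|-1$ free centers. This is possible because $\sum_c|\pi^{-1}(c)|=k=|C|$. Consider a group $B$ of size $m$, and let $I=\pi^{-1}(B)$, so that $|I|=m$. If $m\le q$, apply \eqref{eq:swap} to $I$ and $B$. If $m>q$, pick a free center $f\in B$ with $r_f\le\frac1{m-1}\sum_{c\in B}r_c$, apply \eqref{eq:swap} to $\{i\}$ and $\{f\}$ for every $i\in I$, and note that $\frac m{m-1}\le1+\eps$. In both cases,
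\[
\sum_{i\in I}g_i\le(1+\eps)\sum_{c\in B}r_c+\frac{\eps m}k\|D\|^2.
\]
Summing over the groups and using \eqref{eq:gain}, we get
\begin{equation}\label{eq:sum}
(1-\eps)\|D\|^2\le(1+\eps)\Big(\|QU\|^2+\sum_{c\in C}r_c\Big).
\end{equation}

For $j\in S_i$ we have $\|o_i-b_j\|\le\|o_i-a_j\|$, and $o_i-a_j$ is the $j$-th entry of $D-QU$. Since $b_j$ is constant on each cluster, \eqref{eq:centroid} gives $\sum_j\|u_j-b_j\|^2\le\|QU\|^2+\|D-QU\|^2$. Therefore
\[
\sum_{c\in C}r_c\le\|QU\|^2+\|D-QU\|^2-\|D\|^2=2\|QU\|^2-2\Angle{QU,D}.
\]
Substitute this into \eqref{eq:sum} and use $\frac{1-\eps}{1+\eps}\ge1-2\eps$.
\end{proof}

\section{Algorithm with $k$ Centers}\label{sec:move}

\textbf{Algorithm.} Start with $U=X$ and perform $2q^2$ rounds. In each round, run local search on $U$ to obtain $C$ and $A$, and then update
\[
U\leftarrow U+\frac\eps2\,G,\qquad\text{where }G=(U-A)-3(U-X).
\]
Thus every point is pushed away from its current center and pulled toward its original position. Among all the lists $C$ found, return one that minimizes $\cost_X(C)$.

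\begin{theorem}\label{thm:three}
The algorithm returns $k$ centers of cost at most $(3+20\eps)\OPT$.
\end{theorem}
\begin{proof}
We use the potential
\[
\Phi(U)=\|QU\|^2+\|U-X\|^2,
\]
which is nonnegative and initially equals $\OPT$. Consider one round, and write $W=U-X$ and $E=X-A$. Then $U-A=E+W$ and $G=E-2W$. Moreover, $\cost_X(C)\le\|E\|^2$, because every $a_j$ belongs to $C$. Since $Q$ is an orthogonal projection, the change of the potential in this round satisfies
\begin{equation}\label{eq:step}
\frac2\eps\,\Delta\Phi\le2\Angle{QU,G}+2\Angle{W,G}+\eps\|G\|^2.
\end{equation}
To bound the first term, we apply Lemma~\ref{lem:local} and complete the square:
\begin{align*}
2\Angle{QU,G}&=2\Angle{QU,\,U-A}-6\Angle{QU,QW}\\
&\le3\|QU\|^2-6\Angle{QU,QW}-(1-2\eps)\|E+W\|^2\\
&\le3\|QU-QW\|^2-(1-2\eps)\|E+W\|^2.
\end{align*}
Here $\|QU-QW\|^2=\|QX\|^2=\OPT$. The second term is
\[
2\Angle{W,G}=2\Angle{W,E}-4\|W\|^2=\|E+W\|^2-\|E\|^2-5\|W\|^2.
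\]
Substituting both into \eqref{eq:step}, we obtain
\begin{align*}
\frac2\eps\,\Delta\Phi
&\le3\,\OPT-\|E\|^2-5\|W\|^2+\eps\big(2\|E+W\|^2+\|E-2W\|^2\big)\\
&=3\,\OPT-(1-3\eps)\|E\|^2-(5-6\eps)\|W\|^2\\
&\le3\,\OPT-(1-3\eps)\cost_X(C).
\end{align*}
Over the $2/\eps^2$ rounds, the potential falls by at most $\OPT$ in total. Hence some round has $\frac2\eps\Delta\Phi\ge-\eps\,\OPT$. In that round, since $\eps\le1/6$,
\[
\cost_X(C)\le\frac{3+\eps}{1-3\eps}\,\OPT\le(3+20\eps)\,\OPT.\qedhere
\]
\end{proof}

\section{Algorithm with $\beta k$ Centers}\label{sec:greedy}

\textbf{Algorithm.} Let $q=\lceil22/\delta\rceil$. If $k<q$, try all lists of $k$ candidates from $\calC(X)$ and return the best one. Otherwise, start with the centers $C$ from Theorem~\ref{thm:three}. While $|C|<\lfloor\beta k\rfloor$, add the candidate from $\calC(X)$ that lowers $\cost_X(C)$ the most.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
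If $k<q$, the cost is at most $(1+\eps)\OPT$ by Lemma~\ref{lem:candidates}. So let $k\ge q$, and call $\cost_X(C)-(1+\eps)\OPT$ the \emph{excess}. Initially it is at most $(2+19\eps)\OPT$. Take $U=X$ in Section~\ref{sec:candidates}. Adding $\tilde o_i$ lowers the cost by at least $g_i$, and by \eqref{eq:gain} some $g_i$ is at least $1/k$ times the excess. Thus after $t=\lfloor\beta k\rfloor-k$ steps, the excess is at most $(1-1/k)^t(2+19\eps)\OPT$, and
\[
\cost_X(C)\le\big(1+2e^{-t/k}+20\eps\big)\OPT.
\]
The nonnegative numbers $t/k$ and $\beta-1$ differ by at most $1/k\le\eps$, so $e^{-t/k}\le e^{1-\beta}+\eps$. The approximation factor is therefore at most $1+2e^{1-\beta}+22\eps\le1+2e^{1-\beta}+\delta$. Appendix~\ref{app:time} bounds the running time.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{ADK} A.~Aggarwal, A.~Deshpande, and R.~Kannan. Adaptive sampling for $k$-means clustering. In \emph{APPROX/RANDOM}, 2009.

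\bibitem{ANSW} S.~Ahmadian, A.~Norouzi-Fard, O.~Svensson, and J.~Ward. Better guarantees for $k$-means and Euclidean $k$-median by primal-dual algorithms. In \emph{FOCS}, 2017.

\bibitem{Spectral} A.~Anand, M.~Charikar, V.~Cohen-Addad, R.~Gao, F.~Grandoni, E.~Lee, A.~Sharma, and E.~van Wijland. Spectral dual fitting for $k$-means. arXiv:2607.14654, 2026.

\bibitem{Arya} V.~Arya, N.~Garg, R.~Khandekar, A.~Meyerson, K.~Munagala, and V.~Pandit. Local search heuristics for $k$-median and facility location problems. \emph{SIAM J. Comput.}, 33(3):544--562, 2004.

\bibitem{ACKS} P.~Awasthi, M.~Charikar, R.~Krishnaswamy, and A.~K. Sinop. The hardness of approximation of Euclidean $k$-means. In \emph{SoCG}, 2015.

\bibitem{BGHLWW} J.~Byrka, Y.~Guo, Y.~Hu, S.~Li, C.~Wan, and Z.~Wang. $k$-Clustering via iterative randomized rounding. arXiv:2604.06046, 2026.

\bibitem{Byrka} J.~Byrka, Y.~Guo, Y.~S. Hu, S.~Li, Y.~Shin, P.~Vajanopath, C.~Wan, and Z.~Wang. Iterative randomized rounding for $k$-median in general and Euclidean metrics. arXiv:2610.31229, 2026.

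\bibitem{CCGGLW} M.~Charikar, V.~Cohen-Addad, R.~Gao, F.~Grandoni, E.~Lee, and E.~van Wijland. A $(4+\epsilon)$-approximation for Euclidean $k$-means via non-monotone dual-fitting. In \emph{STOC}, 2026.

\bibitem{CEMN} V.~Cohen-Addad, H.~Esfandiari, V.~Mirrokni, and S.~Narayanan. Improved approximations for Euclidean $k$-means and $k$-median, via nested quasi-independent sets. In \emph{STOC}, 2022.

\bibitem{ENFS} G.~Elidan, M.~Ninio, N.~Friedman, and D.~Schuurmans. Data perturbation for escaping local maxima in learning. In \emph{AAAI}, 2002.

\bibitem{HT} D.~Hsu and M.~Telgarsky. Greedy bi-criteria approximations for $k$-medians and $k$-means. arXiv:1607.06203, 2016.

\bibitem{IKI} M.~Inaba, N.~Katoh, and H.~Imai. Applications of weighted Voronoi diagrams and randomization to variance-based $k$-clustering. In \emph{SoCG}, 1994.

\bibitem{Kanungo} T.~Kanungo, D.~M. Mount, N.~S. Netanyahu, C.~D. Piatko, R.~Silverman, and A.~Y. Wu. A local search approximation algorithm for $k$-means clustering. \emph{Comput. Geom.}, 28:89--112, 2004.

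\bibitem{KN} H.~Kaplan and D.~Naori. Tight bounds for $k$-median++ and improved bounds for $k$-means++. arXiv:2611.18544, 2026.

\bibitem{MMSW} K.~Makarychev, Y.~Makarychev, M.~Sviridenko, and J.~Ward. A bi-criteria approximation algorithm for $k$-means. In \emph{APPROX/RANDOM}, pages 14:1--14:20, 2016. arXiv:1507.04227.

\bibitem{NWF} G.~L. Nemhauser, L.~A. Wolsey, and M.~L. Fisher. An analysis of approximations for maximizing submodular set functions---I. \emph{Math. Programming}, 14:265--294, 1978.

\bibitem{OBGXY} S.~Osher, M.~Burger, D.~Goldfarb, J.~Xu, and W.~Yin. An iterative regularization method for total variation-based image restoration. \emph{Multiscale Model. Simul.}, 4(2):460--489, 2005.

\bibitem{Wei} D.~Wei. A constant-factor bi-criteria approximation guarantee for $k$-means++. In \emph{NIPS}, 2016.

\bibitem{Zinkevich} M.~Zinkevich. Online convex programming and generalized infinitesimal gradient ascent. In \emph{ICML}, 2003.

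\end{thebibliography}

\appendix

\section{Analysis of the Running Time}\label{app:time}

Scale $X$ so that its coordinates are integers; the bit length remains $\poly(L)$. The update in Section~\ref{sec:move} replaces $U$ with $(1-\eps)U+\frac\eps2(3X-A)$, where each $a_j$ is an average of $q$ points of $U$. By induction, after $t$ rounds the coordinates of $U$ are integer multiples of $(2q^2)^{-t}$ and have absolute value at most $(t+1)\|X\|_\infty$. As $t\le2q^2$, all points and candidates have bit length $\poly(L,q)$, and every nonzero cost lies between $2^{-\poly(L,q)}$ and $2^{\poly(L,q)}$.

Each swap multiplies the cost by less than $1-\eps/k$, and local search stops if the cost reaches zero. Hence one run makes at most $kq\cdot\poly(L,q)$ swaps, each found by examining at most $(kn^q)^q$ possibilities. There are $2q^2$ runs. In Section~\ref{sec:greedy}, the exhaustive search examines at most $n^{q^2}$ lists, and the greedy phase takes fewer than $n$ steps with at most $n^q$ candidates each. The total time is $n^{O(q^2)}\poly(L)=n^{O(1/\delta^2)}\poly(L)$. In particular, it is polynomial in the dimension.

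\end{document}
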